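\documentclass[11pt]{article}
\usepackage{xcolor}
\usepackage[colorlinks=true,citecolor=black,urlcolor=gray,linkcolor=black]{hyperref}
\usepackage{fullpage}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\definecolor{lightgray}{rgb}{.85,.85,.85}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\graybox}[1]{\begin{center}\colorbox{lightgray}{\begin{minipage}{6in}#1\end{minipage}}\end{center}}

\title{Breaking the $\sqrt{n}$ Barrier for the Directed Spanner Problem}
\author{Claude}
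\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized polynomial time $\tilde O(n^{1/2-1/290})$-approximation for the sparsest directed $k$-spanner, for every $k$ and arbitrary nonnegative edge lengths. This improves the $\tilde O(\sqrt n)$-approximation of Bhattacharyya and Makarychev~\cite{BM10} and Berman et al.~\cite{BBMRY13}. For unit lengths and every constant $k\ge 3$, we also show that the integrality gap of the flow-based LP has exponent exactly $(t-1)/(2t-1)$, where $t=\lceil k/2\rceil$, and we give a matching rounding algorithm.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed graph on $n$ vertices with nonnegative edge lengths. A subgraph $H=(V,E_H)$ is a \emph{$k$-spanner} of $G$ if
\[
\dist_H(u,v)\le k\cdot \dist_G(u,v)\qquad\text{for all } u,v\in V.
\]
Spanners go back to Peleg and Sch\"affer~\cite{PS89} and Peleg and Ullman~\cite{PU89}. They are used in network synchronization~\cite{PU89}, routing~\cite{TZ01} and property testing~\cite{BGJRW09}.

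The {\sc Directed $k$-Spanner} problem asks for a $k$-spanner with as few edges as possible. For $k=2$ and unit lengths it has an $O(\log n)$-approximation~\cite{KP94,EP01}. For constant $k\ge3$, a ratio of $2^{\log^{1-\eps}n}$ would imply $\mathsf{NP}\subseteq\mathsf{DTIME}(n^{\polylog n})$~\cite{EP07}. Dinitz and Krauthgamer~\cite{DK11} introduced a flow-based linear programming (LP) relaxation and obtained the ratio $\tilde O(n^{2/3})$ for all $k$. Bhattacharyya and Makarychev~\cite{BM10} improved this to $O(\sqrt n\log n)$; see also Berman et al.~\cite{BBMRY13}. For unit lengths, the ratio $\tilde O(n^{1/3})$ is known for $k=3$~\cite{BBMRY13} and $k=4$~\cite{DZ16}. To our knowledge, the exponent $1/2$ has not been improved for any $k\ge5$, even with unit lengths. In the other direction, the LP has integrality gap $\tilde\Omega(n^{1/3-\eps})$~\cite{DK11}, and its Lasserre lifts still have a polynomial gap~\cite{DNZ19}.

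We improve the exponent for all stretches and lengths at once.

\begin{theorem}\label{thm:main}
There is a randomized polynomial time algorithm that, given a directed graph with nonnegative edge lengths and any $k\ge1$, returns a $k$-spanner of expected size $\tilde O(n^{1/2-1/290})\cdot OPT$. The hidden factors do not depend on $k$ or on the lengths.
\end{theorem}

We also determine what the LP can achieve for unit lengths and constant stretch.

\begin{theorem}\label{thm:unit}
Fix an integer $k\ge3$ and let $t=\lceil k/2\rceil$. For graphs with unit edge lengths:
\begin{enumerate}
\item[(a)] A randomized polynomial time algorithm returns a $k$-spanner whose expected size is at most $O(n^{(t-1)/(2t-1)}\log^2n)$ times the value of the flow-based LP.
\item[(b)] For every $\eps>0$ there are arbitrarily large graphs on which this LP has integrality gap $\Omega(n^{(t-1)/(2t-1)-\eps})$.
\end{enumerate}
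\end{theorem}

The exponent is $1/3$ for $k=3,4$, which recovers the known bounds. It is $2/5$ for $k=5,6$ and $3/7$ for $k=7,8$, and it tends to $1/2$. So the exponent $1/2$ of~\cite{BM10} is the best possible for an analysis that covers all $k$ and compares against the LP. Dinitz and Krauthgamer suggested that the integrality gap might be the true approximability threshold. The two theorems show that it is not, for any constant $k\ge147$.

The idea behind Theorem~\ref{thm:main} is the following. Suppose that randomized rounding fails to span an edge $(u,v)$. Rounding still gets part of the way from $u$ and part of the way back from $v$. If the two parts can be joined in many ways, we join them by buying a few random paths. Otherwise, one edge of the missing piece nearly determines the others. In that case we guess one edge of the optimal spanner and find a useful set of edges by a random walk of at most five steps from it.

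Several ingredients come from earlier work. We sample shortest-path trees exactly as in~\cite{BGJRW09,DK11,BM10}. Rounding that is correlated at vertices was used for small stretch in~\cite{DK11,BBMRY13,DZ16}. Our weight updates follow online covering~\cite{AAABN06}, which was applied to spanners in~\cite{GLQ21}. The random walk is inspired by the log-density method~\cite{BCCFV10,CDK12} and by work on small-set expansion~\cite{ABS10}. The gap instance combines the random constraints of~\cite{DK11} with Behrend's spheres~\cite{Beh46} and an alternating product in the style of Hesse~\cite{Hes03}.

\section{Proofs of Main Results}

\subsection{The LP Relaxation}

We treat weakly connected components separately, so we may assume that $OPT\ge n-1$. We also assume that $G$ is simple and that $n$ exceeds a large constant. Let $\ell$ be the length function. Each edge $d=(u,v)\in E$ is a \emph{demand}, with bound $T_d=k\cdot\dist_G(u,v)$. Let $\calP_d$ be the set of paths from $u$ to $v$ of length at most $T_d$. A subgraph \emph{satisfies} $d$ if it contains a path of $\calP_d$, and it is a $k$-spanner exactly when it satisfies all demands. The relaxation of~\cite{DK11} is:
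\graybox{
\[\min \sum_{e\in E}x_e\]
subject to $x,f\ge0$ and
\[
\sum_{P\in\calP_d:\,e\in P}f_P\le x_e\quad\forall d,e\in E,
\qquad\qquad
\sum_{P\in\calP_d}f_P\ge1\quad\forall d\in E.
\]}
Its value $LP$ is at least $n/2$, because the edges incident to any vertex have total weight at least~$1$.

\subsection{Constructing the \texorpdfstring{$k$}{k}-spanner}\label{sec:outline}

For $d=(u,v)$ let $\calV_d=\{w:\dist_G(u,w)+\dist_G(w,v)\le T_d\}$. Given a parameter $m$, call $d$ \emph{thin} if $|\calV_d|\le m$. Both of our algorithms have the following form.
\graybox{
\begin{enumerate}
\item Choose each vertex independently with probability $\min(1,10\ln n/m)$. Add an inward and an outward shortest-path tree at every chosen vertex.
\item Run a rounding procedure for the thin demands.
\item Add a shortest path for every demand that is still unsatisfied.
\end{enumerate}}
Step 1 adds $O(n^2\log n/m)$ edges in expectation. If $d$ is not thin, then with probability at least $1-n^{-10}$ it chooses a vertex of $\calV_d$, and the two trees at that vertex satisfy $d$. Step 2 will satisfy each thin demand with probability $1-O(n^{-5})$, so Step 3 adds $o(1)$ edges in expectation. It remains to design Step 2.

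\subsection{Unit length edges}

In this subsection, constants may depend on $k$ and $\eps$.

\begin{proof}[Proof of Theorem~\ref{thm:unit}(a)]
Let $\alpha=n^{(t-1)/(2t-1)}$ and $m=n/\alpha$, so that $\alpha^t=m^{t-1}$. Solve the LP, which has polynomial size. Step 2 consists of $O(\log n)$ independent repetitions of this trial:
\graybox{For each $i\in[t]$, each vertex $w$ and each integer $0\le j\le\log_2n$, do the following with probability $2^{-j}$: add each edge $e$ entering or leaving $w$ with probability $1-\exp(-2^{j+2}\alpha x_e)$. All choices are independent.}
The expected cost of Steps 1 and 2 is $O(\alpha\log^2n)\cdot LP$. We show that one trial satisfies a thin demand $d=(u,v)$ with constant probability.

Take a unit flow for $d$. Pad its paths to $2t$ steps with free loops at $v$, and view them in a graph with layers $0,\dots,2t$, each a copy of $\calV_d$. While some vertex of this graph carries positive flow less than $1/(4tm)$, delete the paths through it. Less than half of the flow is lost. Rescale the rest to a unit flow $f$. Then $f(e)\le 2x_e$ for every layered copy of an edge $e$, and $f(w)\ge1/(4tm)$ for every vertex that is used.

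Split each used vertex $w$ in an odd layer $2i-1$ into $q=\lceil\alpha f(w)\rceil$ clones that share its flow equally. Let $\pi$ be the law of the Markov chain that starts at $u$ and follows edges in proportion to their flow. It ends at $v$ and uses at most $k$ edges of $G$, since for odd $k$ its last step is a loop. A \emph{segment} is a clone together with one entering and one leaving edge. Thus a route of the chain consists of $t$ segments. Write $\pi(\sigma)$ for the probability that it uses the segment $\sigma$.

For $w$ as above, let $j$ be the largest integer with $2^{-j}\ge\min(1,\alpha f(w))$. Then $2^{j+1}\alpha f(w)\ge q$. If the trial chooses $(i,w,j)$, the edges it adds, together with the free loops, can be coupled to contain a Poisson sample of intensity $2^{j+1}\alpha f(e)$. Divide this sample at random among the $q$ clones. Each clone gets independent Poisson samples of entering and leaving edges, both of total intensity at least $1$. If both are nonempty, let the clone select a random point of each. A clone thus selects a segment with probability at least $2^{-j}(1-1/e)^2\ge\alpha f(w)/(3q)$. Different clones act independently, because $j=0$ when $q>1$. After thinning, each clone selects at most one segment, and $\sigma$ is selected with probability exactly $\alpha\pi(\sigma)/3$.

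Sum over the routes $P$ of the chain to define
\[
Z=\sum_P\pi(P)\prod_{\sigma\in P}\frac{\mathbf 1[\sigma\text{ is selected}]}{\alpha\pi(\sigma)/3}.
\]
Then $\E Z=1$. For nonempty $J\subseteq[t]$, consider a tuple $\sigma_J=(\sigma_i)_{i\in J}$ of segments at the positions in $J$. Given the earlier segments, the chain uses $\sigma_i$ with probability at most $\pi(\sigma_i)/f(w')$, where $w'$ is the first vertex of $\sigma_i$. Hence $\pi(\sigma_J)\le(4tm)^{|J|-1}\prod_{i\in J}\pi(\sigma_i)$. Grouping pairs of routes by their common segments gives
\[
\E Z^2\le1+\sum_{J\ne\varnothing}\sum_{\sigma_J}\frac{\pi(\sigma_J)^2}{\prod_{i\in J}(\alpha\pi(\sigma_i)/3)}
\le1+\sum_{J\ne\varnothing}\frac{(4tm)^{|J|-1}}{(\alpha/3)^{|J|}}=O(1),
\]
since $m\ge\alpha$ and $m^{t-1}=\alpha^t$. So $\Pr(Z>0)\ge1/\E Z^2=\Omega(1)$, and $Z>0$ implies that $d$ is satisfied.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unit}(b)]
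We first build a layered graph with source--sink pairs, and then turn it into a spanner instance. Fix an integer $q\ge\max(6,5/\eps)$ and let $r\to\infty$. Put $s_1=(t-1)q$, $s_2=tq$ and $R=r^{s_1}$. By the pigeonhole principle there are sets of \emph{directions} $\calU\subseteq[r]^{s_1}$ and \emph{colors} $\calC\subseteq[r]^{s_2}$, each lying on a sphere about the origin, with
\[
|\calU|=\Theta(R/r^2),\qquad|\calC|=\Theta(r^{s_2-2}).
\]
Likewise, for each color $c$ there is an integer $\kappa_c$ such that $Z_c=\{z\in[r]^{s_2}:\langle z,c\rangle=\kappa_c\}$ has size $\Omega(r^{s_2-2})$.

A \emph{line} is an arithmetic progression $p_1,\dots,p_t$ with $p_1\in[r]^{s_1}$ and difference in $\calU$. There are $R|\calU|$ lines. Each line gets its own independent uniformly random shifts $g_1,\dots,g_{t-1}\in[r]^{s_2}$.

Let $p$ range over $[tr]^{s_1}$, $z$ over $[2tr]^{s_2}$, $c$ over $\calC$, and $\kappa$ over $[2ts_2r^2]$. The vertices are the sources $(p,c)$, the sinks $(p,c,\kappa)$, the vertices $(i,p,z)^+$ for $1\le i<t$, and the vertices $(i,p,z)^-$ for $1<i\le t$. We include the following edges whenever both ends exist. For each line and each $i<t$ there are \emph{shift edges}
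\[
(i,p_i,z)^+\to(i+1,p_{i+1},z+g_i)^-.
\]
The edges of \emph{color} $c$ at \emph{position} $(i,p)$ are
\begin{align*}
(p,c)&\to(1,p,z)^+\quad(z\in Z_c)&&\text{if }i=1,\\
(i,p,z)^-&\to(i,p,z+c)^+&&\text{if }1<i<t,\\
(t,p,z)^-&\to(p,c,\langle z,c\rangle)&&\text{if }i=t.
\end{align*}
The colored edges do not depend on the shifts. The graph has $2t$ layers, $n_0=\Theta(Rr^{s_2})$ vertices and $O(n_0r^{s_2-2})$ edges. For each line and each color $c$, pair the source $(p_1,c)$ with the sink
\[
\big(p_t,\;c,\;\kappa_c+\langle g_1+\dots+g_{t-1}+(t-2)c,\,c\rangle\big).
\]

Consider any path joining this pair. Its $t-1$ directions average to the direction of the line. They lie on a sphere, so they are all equal, and the path follows the line. Its inner colors $c_2,\dots,c_{t-1}$ then satisfy $\sum_i\langle c_i,c\rangle=(t-2)\|c\|^2$, which forces $c_i=c$ for all $i$. Conversely, the elements of $Z_c$ give $|Z_c|$ edge-disjoint paths joining the pair. So a weight of $O(r^{2-s_2})$ on every edge supports a unit flow for every pair, at total cost $O(n_0)$.

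Now fix a color $c$ and a set $S$ of at most $R^2/r^3$ edges of that color. At most $R/r^2$ positions hold more than $R/r$ edges of $S$. Each position lies on at most $|\calU|$ lines, so at least half of the lines avoid these positions. Along such a line there are at most $(R/r)^t$ ways to choose one edge of $S$ at each position. A given choice extends to a path along the line for at most one value of the shifts, and that value has probability $r^{-s_2(t-1)}=R^{-t}$. So $S$ and the shift edges connect the color-$c$ pair of this line with probability at most $1/2$, independently over lines. They connect all pairs of color $c$ with probability $2^{-\Omega(R^2/r^2)}$. There are only $2^{O(R^2r^{-3}\log r)}$ choices of $c$ and $S$. We can therefore fix the shifts so that connecting all pairs requires more than $|\calC|R^2/r^3=\Omega(n_0R/r^5)$ edges.

If $k=2t$, replace each source by a new source with a single edge to the old one. There are now $k+1$ layers. Between each two consecutive layers add a \emph{detour}: a path on $k-1$ new vertices, with edges from the whole earlier layer to its first vertex and from its last vertex to the whole later layer. Give all these $O(n_0)$ new edges LP value $1$. They span themselves and all layered edges. Finally, add a direct edge for each pair, with LP value $0$. The resulting graph has $n=\Theta(n_0)$ vertices and $LP=O(n)$.

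A source--sink path that uses a detour has more than $k$ edges. So a $k$-spanner contains, for each pair, either its direct edge or a layered path. Replacing direct edges by layered paths multiplies the size by at most $k$. Thus $OPT/LP=\Omega(R/r^5)=\Omega(r^{(t-1)q-5})$, while $n=\Theta(r^{(2t-1)q})$.
\end{proof}

\subsection{General case}

We now prove Theorem~\ref{thm:main}. Fix an optimal spanner $E^*$, and for each demand $d$ a simple path $P_d\in\calP_d$ inside $E^*$. The algorithm tries every integer $N\in[n,n^2]$ and returns the best result. We analyze the run with $N=|E^*|+1$. With $C$ a large absolute constant, set
\begin{gather*}
\alpha=\lceil n^{72/145}\rceil,\qquad
\beta=\Big\lceil\frac{n^2}{\alpha^2N}\Big\rceil,\qquad
m=\alpha\beta,\qquad
h=\lceil C\beta\ln^2n\rceil,\qquad
L=\lceil20\beta^2\ln n\rceil,\\
\eta=54\beta^7L^3,\qquad
\Lambda=(2\eta)^3\lceil N^{1/5}\rceil,\qquad
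\gamma=8L\Lambda .
\end{gather*}
Here $72/145=1/2-1/290$. We will use that
\begin{equation}\label{eq:param}
n^2/m\le\alpha N,\qquad 2\beta^2\le\alpha,\qquad \beta^2\gamma=\tilde O(\beta^{43}N^{1/5})=\tilde O(\alpha).
\end{equation}
The last bound is clear if $\beta=1$. Otherwise $\beta\le2n^2/(\alpha^2N)$, and $N\ge n$ gives $\beta^{43}N^{1/5}=O(n^{43/145+1/5})=O(\alpha)$.

Choose a set $Y$ of \emph{hubs} by taking each vertex independently with probability $1/(2\beta^2)$. By Chernoff and union bounds, the following hold with probability $1-O(n^{-5})$, and we assume them from now on: $|Y|\le n/\beta^2$; $|Y\cap\calV_d|\le\alpha/\beta$ for every thin $d$; and any $L$ consecutive vertices of any $P_d$ include a hub.

\paragraph{The rounding.}
We will compute weights $x_e\in[n^{-2},1]$ by a process in which weights only increase. Edges of weight $1$ are called \emph{bought}. The final weights are rounded as follows. Here $\Delta_j(a,b)$ is the least length of a path from $a$ to $b$ with at most $j$ edges, and $D_j(a,b)$ is the least length of one with at most $j$ edges outside $F$. Both can be computed in polynomial time. They are infinite if there is no such path, and then nothing is added.
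\graybox{
Add a set $F$ that contains each edge $e$ with probability $\min(1,20x_e\ln n)$. Then run $\lceil C\ln n\rceil$ trials of the following steps. All choices are independent.
\begin{enumerate}
\item[(i)] Form vertex sets $A$ and $B$, each containing every vertex with probability $1/\beta$. Add each edge $e$ with head in $A$ with probability $\min(1,\beta x_e)$. Do the same for the edges with tail in $B$.
\item[(ii)] For each $(a,b)\in A\times B$, with probability $\beta/(3\alpha L)$ add a path realizing $\Delta_{3L}(a,b)$.
\item[(iii)] For each hub $y$ and each $r\in\{\beta,2\beta,4\beta,\dots\}$ with $r\le2\alpha$, choose $(y,r)$ with probability $r/(2\alpha)$. If it is chosen, then for each $a\in A$ add a path realizing $D_h(a,y)$ with probability $\beta/r$, and for each $b\in B$ add a path realizing $D_h(y,b)$ with probability $\beta/r$.
\end{enumerate}}
In one trial, the three steps add in expectation at most $2x(E)$, $n^2/m$ and $O(|Y|nh\log n/\alpha)=\tilde O(n^2/m)$ new edges. So the rounding costs $\tilde O(x(E)+\alpha N)$. Call a demand \emph{settled} if the rounding will satisfy it with probability at least $1-n^{-5}$, however the weights are increased before then. Our goal is to settle all thin demands with $x(E)=\tilde O(\alpha N)$.

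\paragraph{Labels and connectors.}
Fix the current weights and a thin demand $d=(u,v)$, and work in $G[\calV_d]$. We compute labels $\phi$ by a variant of Dijkstra's algorithm. Put $\phi(u)=0$. An edge $(w',w)$ with a labeled tail \emph{arrives} at time $\phi(w')+\ell(w',w)$. For each unlabeled vertex, consider the first time by which edges of total weight at least $1$ have arrived at it. Take a vertex for which this time is smallest, make the time its label, and repeat. Vertices left over get the label $\infty$. Labels are assigned in nondecreasing order.

Let $\In(w)$ be the set of edges that arrive at $w$ strictly before $\phi(w)$. Their tails were labeled before $w$, so $x(\In(w))<1$. Let $\phi'(w)$ be the first time by which edges of total weight at least $1/\beta$ have arrived at $w$, or $\infty$ if there is none. Define $\psi(w)$, $\Out(w)$ and $\psi'(w)$ in the same way, starting from $v$ in the reversed graph.

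The set $F$ meets any fixed set of weight at least $1$ with probability at least $1-n^{-20}$. By induction on the order of labeling, with probability at least $1-2n^{-19}$,
\begin{equation}\label{eq:labels}
\dist_F(u,w)\le\phi(w)\quad\text{and}\quad\dist_F(w,v)\le\psi(w)\qquad\text{for all }w\in\calV_d.
\end{equation}
Say that a trial \emph{enters} $a$ if $a\in A$ and the first part of step (i) adds an edge that arrives at $a$ by time $\phi'(a)$. Define \emph{exits} $b$ symmetrically. These events are mutually independent, and each has probability at least $(1-1/e)/\beta\ge1/(2\beta)$ when the corresponding value $\phi'(a)$ or $\psi'(b)$ is finite.

A \emph{connector} for $d$ is a walk $Q$ in $G[\calV_d]$, possibly without edges, whose first vertex $a$ and last vertex $b$ satisfy
\begin{equation}\label{eq:conn}
\phi'(a)+\ell(Q)+\psi'(b)\le T_d.
\end{equation}
Given \eqref{eq:labels}, the demand is satisfied whenever a trial enters $a$ and exits $b$ and the output contains a walk from $a$ to $b$ obeying \eqref{eq:conn}.

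\paragraph{Three claims.}
For each demand the algorithm records a list of \emph{links}. A link is a walk of bought edges that was a connector in the round in which it was recorded. No two links of a demand share an end. The following claims are proved in Section~\ref{sec:claims}.

\begin{claim}\label{cl:links}
A demand with $\beta^2$ links is settled.
\end{claim}

The next claim says that $P_d$ either crosses a cheap fractional cut or has a predictable middle part.

\begin{claim}\label{cl:structure}
Let $d$ be a thin demand with fewer than $\beta^2$ links. In polynomial time we can either certify that $d$ is settled, or find
\begin{itemize}
\item a function $z_d:E\to[0,1]$ that vanishes on bought edges, takes values that are multiples of $n^{-2}$, and has $\sum_ex_ez_d(e)=O(\alpha)$, and
\item a symmetric relation $R_d\subseteq E\times E$ with $|R_d|\le\alpha\eta$,
\end{itemize}
with the following property. If $z_d(P_d)<1$, then $P_d$ contains a connector $Q$ that has at most $L$ edges, shares no end with a link of $d$, and satisfies $E(Q)\times E(Q)\subseteq R_d$.
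\end{claim}

Suppose that we have $z_d$ and $R_d$ for every demand in a set $\calD$ of size $M$. Put
\[
\mu(e,e')=|\{d\in\calD:(e,e')\in R_d\}|,\qquad\deg(e)=\sum_{e'}\mu(e,e').
\]
Consider the random walk on the edges of positive degree that moves from $e$ to $e'$ with probability $\mu(e,e')/\deg(e)$. Let $p^{e_0}_i$ be its distribution after $i$ steps from $e_0$. Put $g_i=\Lambda^i(2\eta)^{-i(i+1)/2}$. The \emph{candidates} are the empty set and the sets
\[
S(e_0,i)=\{e:p^{e_0}_{i+1}(e)\ge1/(\Lambda g_i)\},\qquad\deg(e_0)>0,\quad0\le i\le4.
\]
A set $S$ \emph{helps} $d$ if $S$ and the bought edges together contain a connector for $d$ that shares no end with a link of $d$. This can be tested by shortest path computations. Call $S$ \emph{profitable} if it helps at least $\max(1,M|S|/(\gamma N))$ demands of $\calD$.

\begin{claim}\label{cl:walk}
Let $\varnothing\ne\calD^*\subseteq\calD$. Suppose that each $d\in\calD^*$ is helped by a set $Q_d\subseteq E^*$ with $1\le|Q_d|\le L$ and $Q_d\times Q_d\subseteq R_d$. Let $\lambda(e)=|\{d\in\calD^*:e\in Q_d\}|$, and suppose that every edge with $\lambda(e)>0$ satisfies
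\begin{equation}\label{eq:load}
\lambda(e)\ge\max\big(M/(4N),\;\deg(e)/\eta\big).
\end{equation}
Then some candidate is profitable.
\end{claim}

\paragraph{Computing the weights.}
Initially $x_e=n^{-2}$ for all $e$, and $\calD$ is the set of thin demands. Repeat the following round.
\graybox{
\begin{enumerate}
\item Remove from $\calD$ the demands with $\beta^2$ links. Apply Claim~\ref{cl:structure} to the others, and remove those certified to be settled. Stop if $\calD$ is empty. Otherwise let $M=|\calD|$.
\item If some candidate $S$ is profitable, set $x_e=1$ for all $e\in S$, and record one new link for each demand of $\calD$ that $S$ helps.
\item If no candidate is profitable, let $\bar z=\frac1M\sum_{d\in\calD}z_d$ and update every weight by
\[x_e\leftarrow\min\Big(1,\;x_e+x_e\bar z(e)+\frac{\deg(e)}{\eta M}\Big).\]
\end{enumerate}}
If there are more than $8N(2\ln n+1)$ updates, we abandon the run and return $G$. There are at most $\beta^2n^2$ purchases, since each records a link. Each update lengthens the common denominator of the weights by $O(\log n)$ bits. So every run takes polynomial time.

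\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first bound the number of updates, and then the total weight. The potential
\[
\Phi=\sum_{e\in E^*}\big(\ln x_e+\mathbf1[x_e=1]\big)
\]
never decreases and lies in $[-2N\ln n,N]$. In an update, the term of an unbought edge $e\in E^*$ grows by at least $\frac12\min\big(1,\bar z(e)+\deg(e)/(\eta M)\big)$. We show that $\Phi$ grows by at least $1/8$.

If $z_d(P_d)\ge1$ for at least half of the demands in $\calD$, then $\bar z(E^*)\ge1/2$. Since $\bar z\le1$ and $\bar z$ vanishes on bought edges, $\Phi$ grows by at least $1/4$.

Otherwise, let $\calD^*$ consist of the more than $M/2$ demands with $z_d(P_d)<1$. Let $Q_d$ be the set of unbought edges of the connector given by Claim~\ref{cl:structure}. It is nonempty, because the empty set is not profitable. While some edge $e$ with $\lambda(e)>0$ violates \eqref{eq:load}, remove from $\calD^*$ the $\lambda(e)$ demands with $e\in Q_d$, and recompute $\lambda$. No candidate is profitable, so by Claim~\ref{cl:walk} this process empties $\calD^*$. Each edge is processed at most once, so the steps with $\lambda(e)<M/(4N)$ remove at most $M/4$ demands. The other steps therefore remove at least $M/4$ demands, and each of them has $\lambda(e)/M\le\min(1,\deg(e)/(\eta M))$. Summing over these steps shows that $\Phi$ grows by at least $1/8$.

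Hence the run is not abandoned, and it ends with all thin demands settled. Since $\sum_e\deg(e)\le M\alpha\eta$, an update increases $x(E)$ by $O(\alpha)$. The updates contribute $O(\alpha N\log n)$ in total.

Divide the cost $|S|$ of a purchase equally among the demands it helps. Each pays at most $\gamma N/M$, and each demand pays at most $\beta^2$ times. The $i$-th last demand to leave $\calD$ pays only when $M\ge i$. So the purchases contribute at most $\beta^2\gamma N\sum_{i\le n^2}1/i$, which is $\tilde O(\alpha N)$ by \eqref{eq:param}.

Thus $x(E)=\tilde O(\alpha N)$. The rounding and the other two steps of Section~\ref{sec:outline} have expected cost $\tilde O(\alpha N)=\tilde O(n^{1/2-1/290})\cdot OPT$.
\end{proof}

\subsection{Proofs of Claims~\ref{cl:links}, \ref{cl:structure} and~\ref{cl:walk}}\label{sec:claims}

We begin with the two shorter proofs.

\begin{proof}[Proof of Claim~\ref{cl:links}]
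The set $F$ contains all links. With probability $1-O(n^{-18})$, it satisfies \eqref{eq:labels} for each of the $\beta^2$ labelings under which they were recorded. A trial enters the first vertex of a given link and exits its last vertex with probability at least $1/(4\beta^2)$. These events are independent, since the links share no ends. So each trial succeeds with probability at least $1-e^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:walk}]
Fix $e_0\in\bigcup_dQ_d$ and write $p_i=p_i^{e_0}$. Call $i$ \emph{feasible} if there is a probability distribution $\rho_i$ on $\bigcup_dQ_d$ such that, pointwise,
\[
\rho_i\le1/g_i\qquad\text{and}\qquad\rho_i\le(2\eta)^ip_i.
\]
The point mass at $e_0$ shows that $0$ is feasible. Since $g_5\ge N>|E^*|$, the index $5$ is not. Choose a feasible $i\le4$ such that $i+1$ is not feasible, and let $S=S(e_0,i)$. Note that $|S|\le\Lambda g_i$.

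Define a probability distribution on $\calD^*$ by $\nu(d)=\sum_{e\in Q_d}\rho_i(e)/\lambda(e)$. By \eqref{eq:load}, $\nu(d)\le4LN/(Mg_i)$. Also, for every edge $e'$,
\begin{equation}\label{eq:dom}
\sum_{d:\,e'\in Q_d}\nu(d)\le\sum_{e:\,\lambda(e)>0}\rho_i(e)\frac{\mu(e,e')}{\lambda(e)}\le\eta(2\eta)^ip_{i+1}(e').
\end{equation}

Suppose that the demands with $Q_d\not\subseteq S$ have $\nu$-mass at least $1/2$. Move the mass of each of them to one edge of $Q_d\setminus S$, and normalize to get a distribution $\rho_{i+1}$. By \eqref{eq:dom}, $\rho_{i+1}\le(2\eta)^{i+1}p_{i+1}$. Its support is outside $S$, so $\rho_{i+1}\le(2\eta)^{i+1}/(\Lambda g_i)=1/g_{i+1}$. Then $i+1$ is feasible, a contradiction.

So the demands with $Q_d\subseteq S$ have mass more than $1/2$. Their number is positive and at least $Mg_i/(8LN)\ge M|S|/(\gamma N)$, and $S$ helps all of them.
\end{proof}

The difficulty in Claim~\ref{cl:structure} is that connectors may have many edges. We need three auxiliary claims to handle this. In the first two, $x$ denotes the final weights. Call an edge $(w',w)$ \emph{$(a,j)$-violating} if
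\[
D_j(a,w')+\ell(w',w)<D_j(a,w).
\]
Such an edge is not in $F$. Call $F$ \emph{good} if, for all $a,w\in V$ and $j\ge0$, the $(a,j)$-violating edges entering $w$ have total weight less than $1$, and the same holds in the reversed graph. The first claim is a sampling lemma in the spirit of~\cite{KKT95}.

\begin{claim}\label{cl:good}
The set $F$ is good with probability $1-O(n^{-17})$.
\end{claim}

\begin{proof}
It suffices to consider $a\ne w$ and $j\le n$. Give each edge $(w',w)$ the key $D_j'(a,w')+\ell(w',w)$, where $D'_j$ is computed in $G-w$. The keys do not depend on which edges entering $w$ lie in $F$. Sort these edges by key and take the shortest prefix of weight at least $1$. (If there is none, we are done.) With probability at least $1-n^{-20}$ the prefix meets $F$, and then $D_j(a,w)$ is at most its last key.

If $(w',w)$ is violating, then $D_j(a,w')<D_j(a,w)$, so a path realizing $D_j(a,w')$ avoids $w$. The key of this edge is therefore less than $D_j(a,w)$. So all violating edges come before the last edge of the prefix, and their weight is less than $1$. Take a union bound over $a$, $w$, $j$ and both orientations.
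\end{proof}

The second claim turns a flow of value $\alpha$ into one path with only $h$ edges outside $F$. There is no loss in length, which is what lets us handle arbitrary lengths.

\begin{claim}\label{cl:reroute}
Let $F$ be good. Let $\calQ$ be a multiset of $K=\alpha n^2$ simple paths on a set of at most $m$ vertices, such that each edge $e\notin F$ lies on at most $n^2x_e$ of them. Assign a real number $\sigma(a)$ to each first vertex $a$ of a path in $\calQ$. For each last vertex $y$, let $\theta(y)$ be the maximum of $\sigma(a)+\ell(Q)$ over all $a$ and all paths $Q\in\calQ$ from $a$ to $y$. Then some first vertex $a$ and some last vertex $y$ satisfy $\sigma(a)+D_h(a,y)\le\theta(y)$.
\end{claim}

\begin{proof}
We prune $\calQ$ and then run a random walk that keeps switching between its paths. The walk is short enough with probability at least $n^{-4}$, and it can be replaced by a path with at most $h$ edges outside $F$ with probability $1-O(n^{-5})$.

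\emph{Pruning.} Let $K_w$ be the current number of paths through $w$. While some path $Q$ has $\sum_{w\in Q}1/K_w>2m(1+\ln K)/K$, remove it. Over all removals, each vertex contributes at most $1+\ln K$ to these sums, so at most half of the paths are removed. Recompute $\theta$, which can only decrease. From now on $K_w$ is fixed. Put $\omega(w)=\lceil K/K_w\rceil$ and $U=\lceil8m(1+\ln K)\rceil$. On each remaining path, the values $\omega(w)$ sum to at most $U/2$.

\emph{Lateness.} The \emph{lateness} of a walk $Q$ from a first vertex $a$ to a last vertex $y$ is $\sigma(a)+\ell(Q)-\theta(y)$. Paths in $\calQ$ have lateness at most $0$. If $Q\in\calQ$ starts at $a$, its \emph{time} at $w\in Q$ is $\sigma(a)+\ell(Q[a,w])$. Let $\xi$ be the largest difference between the times of two paths at a common vertex. Suppose that a walk has $j$ edges, each lying on some path of $\calQ$. Its lateness telescopes into $j+1$ such differences, one at each vertex, so
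\begin{equation}\label{eq:late}
|\text{lateness}|\le(j+1)\xi.
\end{equation}
If $\xi>0$, take two paths and a vertex that attain $\xi$. Follow the earlier path up to that vertex, continue along the later path, and erase cycles. Add the resulting path to $\calQ$. It has lateness at most $-\xi$, its $\omega$-sum is at most $U$, and it uses no new edges.

\emph{The walk.} Let $s=\lceil6\ln n\rceil$. For each $Q\in\calQ$ and each integer \emph{offset} $o$ with $|o|\le sU$, make a \emph{copy} $(Q,o)$. Give it mass proportional to $e^{-|o|/U}$, with total mass $1$ over all copies. For each $w\in Q$, the copy passes through the \emph{state} $(w,i)$ whose \emph{level} $i$ is $o$ plus the sum of $\omega$ along $Q$ up to and including $w$.

Draw a copy according to mass and start at its last state. Then repeat the following step. Draw a copy through the current state, with probability proportional to mass. If the state is the first one of that copy, stop. Otherwise move to the preceding state of that copy. A move from $(w,i)$ lowers the level by $\omega(w)$. Hence the values $\omega(w)$ of the visited states always sum to at most $(2s+1)U$.

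By downward induction on the level, the probability of visiting a state equals the total mass of the copies through it. So the probability of drawing a given copy at a given one of its states equals the mass of the copy. In particular, the initial copy and the copy at which we stop are both distributed according to mass. Read forwards, the trajectory is a walk in $G$ from a first vertex to a last vertex. By linearity, its expected lateness is the average lateness in $\calQ$, which is at most $-\xi/(K+1)$. By \eqref{eq:late}, its lateness is at most $(2s+1)U\xi$ in absolute value. So, whether or not $\xi=0$,
\begin{equation}\label{eq:ontime}
\Pr(\text{lateness}\le0)\ge\frac1{(K+1)(2s+1)U}\ge n^{-4}.
\end{equation}

Call a state \emph{central} if its level lies in $[-(s-1)U,sU]$. With probability $1-O(n^{-6})$, the initial and final offsets are at most $(s-1)U$ in absolute value, and then all visited states are central. At a central state $(w,i)$, every path through $w$ has exactly one copy, and the masses of these copies differ by a factor of at most $3$. So each path is drawn there with conditional probability at most $3/K_w\le3\omega(w)/K$.

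\emph{Edges outside $F$.} Fix any vertex $a$. Keep a counter $j$, initially $h$. While it is positive, decrease it by one whenever the walk moves backwards over an $(a,j)$-violating edge. Since $F$ is good, the $(a,j)$-violating edges entering $w$ lie on at most $n^2+1\le2n^2$ paths. So at a central state $(w,i)$, the conditional probability of a decrease is at most $6\omega(w)/\alpha$. These bounds sum to at most $6(2s+1)U/\alpha=O(\beta\log^2n)$ on every trajectory. If $J$ counts the decreases at central states, the usual exponential supermartingale gives $\E\,2^J\le\exp(O(\beta\log^2n))$. For large $C$ this yields $\Pr(J\ge h)\le n^{-6}$.

Take a union bound over $a$ and compare with \eqref{eq:ontime}. There is a trajectory with lateness at most $0$ on which no counter reaches $0$. Let it run from $a$ to $y$, and consider the counter of this $a$. At each edge $(w',w)$ of the trajectory we have $D_j(a,w)\le D_{j'}(a,w')+\ell(w',w)$, where $j$ and $j'$ are the counter values at $w$ and $w'$. Indeed, either the edge is not violating and $j'=j$, or $j'=j-1$. Summing, $D_h(a,y)$ is at most the length of the trajectory, which is at most $\theta(y)-\sigma(a)$.
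\end{proof}

Now return to the current weights and a thin demand $d$. A \emph{hub connector} is a connector made of a simple path $Q_1$ from $a$ to a designated hub $y$ and a simple path $Q_2$ from $y$ to $b$. Consider the following LP. It has nonnegative variables $\zeta_w$ for the vertices and $\zeta_e$ for the unbought edges of $G[\calV_d]$, and $\zeta_e=0$ on all other edges.
\begin{equation}\label{eq:cut}
\min\ \sum_ex_e\zeta_e+\sum_w\zeta_w\qquad\text{s.t.}\quad\zeta_a+\sum_{e\in Q_1}\zeta_e+\sum_{e\in Q_2}\zeta_e+\zeta_b\ge1\quad\text{for all hub connectors.}
\end{equation}

\begin{claim}\label{cl:hubs}
If the value of \eqref{eq:cut} is at least $13\alpha$, then $d$ is settled.
\end{claim}

\begin{proof}
A basic optimal solution of the dual LP has at most $n^2$ nonzero entries. Round them down to multiples of $n^{-2}$. This yields a multiset of $12\alpha n^2$ hub connectors, in which each unbought edge $e$ is used at most $n^2x_e$ times and each vertex is an end at most $n^2$ times. These bounds remain true when weights increase, and $F$ contains all bought edges.

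Fix a good $F$ that satisfies \eqref{eq:labels}. It suffices to show that a trial succeeds with constant probability. For $y\in Y\cap\calV_d$, let $n^2f_y$ be the number of our connectors with designated hub $y$. Let $r_y$ be the least number in $\{\beta,2\beta,4\beta,\dots\}$ that is at least $f_y/12$. Then $r_y\le2\alpha$ and
\[
\sum_yr_y\le\beta|Y\cap\calV_d|+\sum_yf_y/6\le3\alpha.
\]
Let $\tau(y)$ be the $r_y$-th smallest of the values $\phi'(a)+D_h(a,y)$, $a\in\calV_d$, or $\infty$ if $|\calV_d|<r_y$. Mark the vertices $a$ whose value is strictly smaller than $\tau(y)$. Define $\tau'(y)$ from the values $D_h(y,b)+\psi'(b)$, and mark vertices in the same way. Over all hubs, at most $6\alpha$ vertices are marked. So at least $6\alpha n^2$ connectors have no marked end.

Call $y$ \emph{useful} if $\tau(y)+\tau'(y)\le T_d$. A connector whose hub is not useful has
\[
\phi'(a)+\ell(Q_1)<\tau(y)\qquad\text{or}\qquad\ell(Q_2)+\psi'(b)<\tau'(y).
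\]
Suppose that $\alpha n^2$ connectors with unmarked ends satisfy the first inequality. Apply Claim~\ref{cl:reroute} to their paths $Q_1$, with $\sigma=\phi'$. It gives an unmarked $a$ and a hub $y$ with $\phi'(a)+D_h(a,y)<\tau(y)$, a contradiction. The same argument in the reversed graph applies to the second inequality. So at least $4\alpha n^2$ connectors have useful hubs, and the values $r_y$ of the useful hubs sum to at least $\alpha/3$.

With probability at least $1-e^{-1/6}$, step (iii) chooses $(y,r_y)$ for some useful $y$. Fix such a hub. There are $r_y$ vertices $a$ with $\phi'(a)+D_h(a,y)\le\tau(y)$. Each is independently entered and joined to $y$ with probability at least $\frac1{2\beta}\cdot\frac\beta{r_y}$. The same holds independently on the other side of $y$. So, with conditional probability at least $(1-e^{-1/2})^2$, the output contains a walk from $u$ to $v$ of length at most $\tau(y)+\tau'(y)\le T_d$.
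\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:structure}]
We work in $G[\calV_d]$ and build $z_d$ as a sum of nonnegative functions that vanish on bought edges. The \emph{cost} of a function $z$ is $\sum_ex_ez(e)$. At the end we cap the sum at $1$ and round it up to multiples of $n^{-2}$. This adds at most $1$ to the cost and preserves the inequality $z_d(P_d)\ge1$ if it held. The construction does not use $P_d$; as we go, we record what follows from the assumption $z_d(P_d)<1$.

\emph{I. Finding the connector.} Call an edge $(w,w')$ a \emph{bridge} if $\phi(w)+\ell(w,w')+\psi(w')\le T_d$. If some vertex has $\phi(w)+\psi(w)\le T_d$, or if the bridges have total weight at least $1$, then $d$ is settled by \eqref{eq:labels}. Otherwise add $1$ to $z_d$ on every bridge. For each $w$, also add $1$ on the edges that arrive at $w$ strictly before $\phi'(w)$, and on the corresponding edges for $\psi'(w)$. The cost is at most $1+2m/\beta=O(\alpha)$.

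Every vertex $w$ of $P_d$ satisfies
\[
\ell(P_d[u,w])<\phi(w)\qquad\text{or}\qquad\ell(P_d[w,v])<\psi(w).
\]
The first inequality fails at $u$ and the second fails at $v$. Let $a\ne u$ be the first vertex that satisfies the first, and let $b\ne v$ be the last vertex that satisfies the second. The predecessor of $a$ satisfies the second inequality. If it were $b$, then $(b,a)$ would be a bridge, contrary to $z_d(P_d)<1$. So $b$ equals $a$ or comes after it.

By the choice of $a$, the edge of $P_d$ entering $a$ arrives by time $\ell(P_d[u,a])<\phi(a)$, so it lies in $\In(a)$. It does not arrive before $\phi'(a)$, because $z_d(P_d)<1$. Hence $\phi'(a)\le\ell(P_d[u,a])$. In the same way, the edge of $P_d$ leaving $b$ lies in $\Out(b)$, and $\psi'(b)\le\ell(P_d[b,v])$. So $Q=P_d[a,b]$ is a connector.

To \emph{charge} a vertex $w$ an amount $\zeta$ means to add $\zeta$ to $z_d$ on $\In(w)$ and on $\Out(w)$. This costs at most $2\zeta$. The charges of both $a$ and $b$ count towards $z_d(P_d)$. Charge $1$ to every end of a link. This costs $O(\alpha)$ by \eqref{eq:param}, and ensures that $Q$ shares no end with a link.

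\emph{II. Excluding long connectors.} Separating the constraints of \eqref{eq:cut} means finding a cheapest path under a length bound, in two copies of $G[\calV_d]$ joined at the hubs. This problem has a fully polynomial approximation scheme that obeys the length bound exactly~\cite{Has92,LR01}. As in~\cite{DK11}, the ellipsoid method with this approximate separation oracle finds a feasible solution $\zeta$ within a factor $2$ of optimal. If its value exceeds $26\alpha$, then $d$ is settled by Claim~\ref{cl:hubs}. Otherwise add $\zeta_e$ to each $z_d(e)$ and charge $\zeta_w$ to each vertex $w$, at cost $O(\alpha)$. Now $z_d(P_d)<1$ implies that $Q$ contains no hub. So $Q$ has fewer than $L$ vertices.

\emph{III. Bounding the number of pairs of ends.} Let $c=3\beta L$. Form a bipartite graph $\Gamma$ on two copies of $\calV_d$, joining $a'$ to $b'$ if
\[
\phi'(a')+\Delta_{3L}(a',b')+\psi'(b')\le T_d.
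\]
Greedily take an edge-maximal subgraph of maximum degree at most $c$.

Suppose that it has at least $\alpha c$ edges, and keep exactly $\alpha c$ of them. Thin the events of entering and exiting their ends to have probability exactly $p=1/(2\beta)$. Step (ii) picks a pair of $A\times B$ with probability $q=\beta^2/(\alpha c)$. Let $Z$ count the kept edges $(a',b')$ for which a trial enters $a'$, exits $b'$ and picks the pair. Then $\E Z=\alpha cp^2q=1/4$. Since $2cpq=\beta/\alpha\le1$,
\[
\E Z^2\le(\E Z)^2+(1+2cpq)\,\E Z\le9/16.
\]
So $\Pr(Z>0)\ge1/9$, and $d$ is settled.

Otherwise let $X_1$ be the set of vertices with a copy of degree $c$ in the subgraph. Then $|X_1|\le2\alpha$. By maximality, every $b'\notin X_1$ has fewer than $c$ neighbors in $\Gamma$ outside $X_1$. Charge $1$ to each vertex of $X_1$, so that $a,b\notin X_1$.

\emph{IV. The relation.} For $w\in\calV_d$ and $a'\in\calV_d\setminus X_1$, define
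\begin{align*}
\chi(w)&=\min_{b'\in\calV_d\setminus X_1}\big(\Delta_L(w,b')+\psi'(b')\big),\\
W(a')&=\{w\in\calV_d:\phi'(a')+\Delta_{2L}(a',w)+\chi(w)\le T_d\}.
\end{align*}
If $w\in W(a')$, then $a'$ is adjacent in $\Gamma$ to any vertex $b'$ attaining $\chi(w)$. So each $w$ lies in fewer than $c$ of the sets $W(a')$. Hence the set $X_2=\{a':|W(a')|>\beta c\}$ has size at most $mc/(\beta c)=\alpha$. Charge $1$ to each of its vertices, so that $a\notin X_2$. The total cost of $z_d$ is $O(\alpha)$.

For each $w\in\calV_d$, let $a_w$ minimize $\phi'(a')+\Delta_L(a',w)$ over $a'\in\calV_d\setminus(X_1\cup X_2)$. (If this set is empty, then $z_d(P_d)\ge1$ and we take $R_d=\varnothing$.) Let $R_d$ consist of the ordered pairs of edges such that, for some $w$, one of the edges has tail $w$ and the other three endpoints lie in $W(a_w)$. This relation is symmetric, and $|R_d|\le2m(\beta c)^3=\alpha\eta$.

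Finally, let $w,w'\in Q$, with $w'$ equal to $w$ or after it. Since $Q$ has at most $L$ edges,
\[
\phi'(a_w)+\Delta_{2L}(a_w,w')+\chi(w')\le\phi'(a)+\ell(Q[a,w])+\ell(Q[w,w'])+\ell(Q[w',b])+\psi'(b)\le T_d.
\]
So $w'\in W(a_w)$. Given two edges of $Q$, take $w$ to be the tail of the earlier one. This shows that $E(Q)\times E(Q)\subseteq R_d$.
\end{proof}

\section{Conclusion}

We have shown that {\sc Directed $k$-Spanner} can be approximated polynomially better than $\sqrt n$, for every stretch and all edge lengths. For unit lengths and constant stretch we found the exact exponent of the integrality gap of the flow-based LP. Together, the two algorithms give the ratio $\tilde O(n^{1/2-1/\min(4\lceil k/2\rceil-2,\,290)})$ in that setting.

The constant $1/290$ is small, and we have no reason to think that it is optimal. Most of the loss comes from the bound on $|R_d|$, which is paid at every step of the random walk. We do not know whether the ratio $\tilde O(n^{1/3})$, known for $k\le4$ and unit lengths, can be achieved for all $k$. By Theorem~\ref{thm:unit}(b), already for $k=5$ this would need a stronger lower bound on $OPT$ than the flow-based LP provides.

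\end{document}
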